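# Finite-dimensional simple modules of ıquantum groups of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite-dimensional simple modules of every ıquantum group of finite type, for generic $q$ and up to sign automorphisms. The modules are not assumed to have a classical limit. When $\mathfrak k$ and $\mathfrak g$ have equal rank, the simple modules correspond to the primitive ideals of the quantum group whose Goldie rank representation generates the Macdonald representation of $\mathfrak k$. In the remaining types we prove complete reducibility and show that there are at most two series of simple modules, related by $q\mapsto -q$.

## 1. Introduction

### 1.1 Setting

Let $\mathbb F=\overline{\mathbb C(q)}$. This field is isomorphic to $\mathbb C$, so one may equally take $\mathbb F=\mathbb C$ with $q$ transcendental.

Let $\mathfrak g$ be a complex simple Lie algebra, with Cartan subalgebra $\mathfrak h\cong\mathfrak h^*$, roots $\Phi$, Weyl group $W$, and root and weight lattices $Q\subset P$. Let $U$ be the quantum group with generators $E_i,F_i,K_\nu$ $(\nu\in P)$, where $K_\nu E_iK_{-\nu}=q^{(\nu,\alpha_i)}E_i$ and
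$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$
Finite-dimensional $U$-modules are taken to be of type 1, and $V(\mu)$ is the simple one of highest weight $\mu$.

Fix a Satake diagram $(I_\circ\cup I_\bullet,\tau)$. Put $\theta=-w_\bullet\tau$, and let $\mathfrak k\subset\mathfrak g$ be the corresponding fixed subalgebra. The ıquantum group $B\subset U$ is the right coideal subalgebra generated by the quantum group $U_\bullet$ of $I_\bullet$, the $K_\nu$ with $\nu\in P^\theta$, and
$$B_i=F_i+c_iT_{w_\bullet}(E_{\tau i})K_i^{-1}\qquad(i\in I_\circ).$$
Different admissible parameters give isomorphic $\mathbb F$-algebras [Wat, §2.5], so we choose them as convenient. We write $\operatorname{Irr}B$ for the set of finite-dimensional simple modules.

Let $B_0\subset B$ be the version with $Q^\theta$ in place of $P^\theta$. On a finite-dimensional simple module over either algebra, the $K_\nu$ are diagonalizable with weights in one $q^Q$-coset. Hence restriction maps $\operatorname{Irr}B$ onto $\operatorname{Irr}B_0$, and its fibres are the orbits of the characters of $P^\theta/Q^\theta$. So it suffices to treat either algebra.

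Let $t:Q\to\{\pm1\}$ be a character trivial on $Q\cap(1-\theta)P$, and let $\epsilon:P\to\{\pm1\}$ be any character. The automorphism
$$E_i\mapsto t(\alpha_i)E_i,\qquad F_i\mapsto t(\alpha_i)\epsilon(\alpha_i)F_i,\qquad K_\nu\mapsto\epsilon(\nu)K_\nu$$
multiplies each generator of $B$ by a sign. Let $\Sigma$ be the finite group of these *sign twists*. Define $\Sigma_0$, acting on $B_0$, in the same way with $Q$ in place of $P$.

### 1.2 Previous results

The classification of $\operatorname{Irr}B$ has been open since Letzter introduced these algebras [Le]; see the introductions of [Wat], [SW] and [Sch]. The best known results are these.

- Types AI, AII and DII were classified by Iorgov–Klimyk [IK], Molev [Mo] and Kolb–Stephens [KSte]. Already in type AI there are modules with no classical limit.
- Watanabe classified the "classical weight modules" in several classical types [Wat].
- In type AIII, small ranks are treated in [AKR] and [SW]. In quasi-split type AIII, L. Wang showed that simple weight modules are quotients of Verma modules [Wan].
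- Schlösser classified the one-dimensional modules in all types [Sch].

Lu–Yang–Zhang constructed PBW bases in all finite types [LYZ], and Song–Zhang studied representations at roots of unity [SZ].

### 1.3 Results

Let $T=\operatorname{Hom}(P,\mathbb F^\times)$. For $s\in T$ put
$$\Phi_s=\{\alpha\in\Phi: s(\alpha)\in q^{(\alpha,\alpha)\mathbb Z}\}.$$
This is a root system. Let $W_s$ be its Weyl group. Let $\mathfrak g_s$ be the complex reductive Lie algebra with Cartan subalgebra $\mathfrak h$ and roots $\Phi_s$; it need not embed in $\mathfrak g$.

There is a unique $\lambda_s\in\mathbb Q\Phi_s$ with $s(\alpha)=q^{2(\lambda_s,\alpha)}$ for all $\alpha\in\Phi_s$, and it is integral for $\mathfrak g_s$. We represent each element of $T/W$ by a point $s$ with $\lambda_s$ dominant for $\Phi_s\cap\Phi^+$.

Let $\operatorname{Prim}(s)$ be the finite set of primitive ideals of $U(\mathfrak g_s)$ with infinitesimal character $\lambda_s$. For regular $\lambda_s$ it is the set of left cells of $W_s$. In general it is the subset cut out by the $\tau$-invariant. Each $\bar J\in\operatorname{Prim}(s)$ has a Goldie rank representation $\sigma(\bar J)\subset\mathbb C[\mathfrak h]$, which is the special representation of its cell, realized in lowest degree [Ja, BV].

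If $\operatorname{rk}\mathfrak k=\operatorname{rk}\mathfrak g$, the roots of $\mathfrak k$ form a subsystem $\Phi_{\mathfrak k}\subset\Phi$, well defined up to $W$. Its Macdonald representation is
$$\sigma_{\mathfrak k}=\mathbb CW\cdot\pi_{\mathfrak k},\qquad \pi_{\mathfrak k}=\prod_{\alpha\in\Phi_{\mathfrak k}^+}\alpha .$$

**Theorem A.** *Suppose $\operatorname{rk}\mathfrak k=\operatorname{rk}\mathfrak g$. There is a bijection*
$$\operatorname{Irr}(B)/\Sigma\ \longleftrightarrow\ \bigsqcup_{s\in T/W}\{\bar J\in\operatorname{Prim}(s):\sigma(\bar J)\subset\sigma_{\mathfrak k}\}.$$
*The modules attached to $(s,\bar J)$ are the simple modules of the finite-dimensional semisimple algebra $B/B\phi(J)$. Here $\phi$ is the K-matrix homomorphism of §2, and $J$ is the annihilator of a highest weight module, defined in §5.*

*If $\Phi_s$ is conjugate to $\Phi_{\mathfrak k}$, then such a $\bar J$ is the annihilator of a finite-dimensional simple module $\bar L$, and the corresponding modules $X$ satisfy*
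$$|\Sigma X|\,(\dim X)^2=2^{\operatorname{rk}P^\theta}(\dim\bar L)^2 .$$

**Examples.**

1. In type AIII or AIV, let $\mathfrak k=\mathfrak s(\mathfrak{gl}_p\oplus\mathfrak{gl}_{n-p})$ and $s=(s_1,\dots,s_n)$. If the $s_i$ are distinct and form two classes modulo $q^{2\mathbb Z}$, of sizes $p$ and $n-p$, there is one orbit of simple modules. If $s_i=cq^{2m_i}$ with all $m_i\in\mathbb Z$, there is one orbit for each semistandard tableau with entries $m_i$ and two columns of lengths $p$ and $n-p$. Otherwise there are none.
2. In split type $G_2$, there is one orbit for each $s$ with $\Phi_s$ of type $A_1\times A_1$ and $\lambda_s$ regular, and there are no others.
3. In split type $F_4$, the representation $\sigma_{\mathfrak k}$ is special of dimension 9. So there are nine orbits whenever $\Phi_s=\Phi$ and $\lambda_s$ is regular.

For the second theorem, call $i\in I_\circ$ *split* if $\theta\alpha_i=-\alpha_i$. Take $c_i=q^{-1}$ for split $i$, and $c_i=c_{\tau i}=\pm1$ otherwise. Embed $\mathbb F$ in the field $\Omega$ of Puiseux series in $h=q-1$.

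A finite-dimensional $B_0$-module is *classical* if the $K_\nu$ are diagonalizable with eigenvalues in $q^{\mathbb Z}$ and no eigenvalue of any $B_i$ has a pole at $h=0$. A $\mathfrak k$-module is *genuine* if the generators $e_i+f_i$, for $i$ split, have eigenvalues in $\frac12+\mathbb Z$.

**Theorem B.** *Suppose the type is AI (with $\mathfrak g\ne\mathfrak{sl}_2$), AII, DII, EI, EIV, EV, EVIII, or DI with $\mathfrak k=\mathfrak{so}_p\oplus\mathfrak{so}_{2n-p}$ and $3\le p\le n$.*

1. *Every finite-dimensional $B_0$-module is completely reducible.*
2. *Specialization at $q=1$ is a dimension-preserving bijection from the simple classical modules to the finite-dimensional simple $\mathfrak k$-modules.*
3. *In types AII, DII and EIV, every module in $\operatorname{Irr}B_0$ is a sign twist of a classical one. In the other types, the remaining $\Sigma_0$-orbits correspond bijectively to the genuine finite-dimensional simple $\mathfrak k$-modules, taken modulo the sign twists $t$.*

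Theorem B includes every type with $\operatorname{rk}\mathfrak k<\operatorname{rk}\mathfrak g$. It is new outside AI, AII and DII. An ıquantum group of a semisimple Lie algebra is a tensor product of the algebras above and of ordinary quantum groups. So the two theorems cover all finite types.

**Origin of the ideas.** Theorem A is modelled on Losev's theorem for finite W-algebras [Lo]. It is also suggested by the geometry of spherical conjugacy classes [CCC]. The map $\phi$ comes from [KSto, Ko2]. Section 5 adapts classical arguments of Soergel, Bernstein–Gelfand, Joseph and Vogan. The substitution $q\mapsto-q$ in §7 is related to the twistors of [CFLW] and to Wenzl's work in type AI [We].

## 2. Ideals of $B$ and ideals of the quantum group

In §§2–6 the ranks are equal, so $\theta=w_\bullet w_0\in W$. The *level* is the linear form with $\operatorname{lev}\alpha_i=1$ for $i\in I_\circ$ and $\operatorname{lev}\alpha_j=0$ for $j\in I_\bullet$. It satisfies $\operatorname{lev}\circ\,\theta=-\operatorname{lev}$.

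### 2.1 The K-matrix homomorphism

Let $A\subset U$ be the locally finite part for the action $a\triangleleft u=S(u_1)au_2$. A subspace is *stable* if this action preserves it. Write the universal R-matrix as
$$\mathcal R=\Big(\sum_rx_r\otimes y_r\Big)q^{-(\mathrm{wt},\mathrm{wt})},$$
where $x_r\in U^+$ and $y_r\in U^-$ have weights $|r|$ and $-|r|$. Put $\mathcal Z=\mathcal R_{21}\mathcal R$ and $a(\xi,v)=(\mathrm{id}\otimes\xi)\mathcal Z(1\otimes v)$.

We use the following standard facts [Jo, §7.1], [BS].

- The map $a:\bigoplus_\mu V(\mu)^*\otimes V(\mu)\to A$ is bijective.
- We have $a(\xi,v)\triangleleft u=a(\xi u_1,S(u_2)v)$ and $\Delta A\subset A\otimes U$.
- The grouplike elements of $A$ are the $K_{2\kappa}$ with $\kappa\in P^+$. The space $K_{2\kappa}\triangleleft U$ is the summand belonging to the module of lowest weight $-\kappa$.

Choose the parameters $c_i$ as in [BK]. Let $k$ be the universal K-matrix multiplied by the ribbon element. It acts naturally on each finite-dimensional $U$-module $V$. By [BK] and [Ko2] it has the following properties.

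- **(K1)** $k$ commutes with $B$, and $\mathcal R_{21}k_2\mathcal R\in B\otimes\operatorname{End}V$.
- **(K2)** $\Delta(k)\mathcal Z=\mathcal R_{21}k_2\mathcal Rk_1$.
- **(K3)** $kV_\eta\subset\sum_\beta V_{\theta\eta+\beta}$, where $\beta$ runs over $Q^+\cap(1-\theta)Q$. The component with $\beta=0$ is bijective.

The identity $(\mathrm{id}\otimes\Delta)(\mathcal Z)\mathcal Z_{23}=\mathcal R_{32}\mathcal Z_{13}\mathcal R_{23}\mathcal Z_{12}$ determines the multiplication of $A$. Comparing it with (K2) shows that $\chi(a(\xi,v))=\xi(kv)$ is a character of $A$. Since $(\Delta\otimes\mathrm{id})\mathcal Z=\mathcal R_{32}\mathcal Z_{13}\mathcal R_{23}$, property (K1) gives an algebra homomorphism
$$\phi=(\chi\otimes\mathrm{id})\Delta:A\to B .$$

By (K1), $\chi(a\triangleleft b)=\varepsilon(b)\chi(a)$ for $b\in B$. We also have
$$\Delta(a\triangleleft u)=(a_1\triangleleft u_2)\otimes S(u_1)a_2u_3.\tag{2.1}$$
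Since $\Delta B\subset B\otimes U$, these two facts give
$$\phi(a)\,b=b_1\,\phi(a\triangleleft b_2)\qquad(a\in A,\ b\in B).\tag{2.2}$$
In particular, $\phi$ commutes with $\triangleleft\, U_\bullet$ and maps the centre of $U$ into the centre of $B$.

For a stable ideal $J\subset A$ and an ideal $I\subset B$, put
$$J_\dagger=B\phi(J),\qquad I^\dagger=\{a\in A:\phi(a\triangleleft U)\subset I\}.$$
Then $I^\dagger$ is a stable ideal. By (2.2), $J_\dagger$ is a two-sided ideal and $(JJ')_\dagger=J_\dagger J'_\dagger$.

For $v\in V_\eta$ and $\xi\in(V_\zeta)^*$, the element $a(\xi,v)$ has weight $\eta-\zeta$, and
$$\phi(a(\xi,v))=\sum_{r,r'}\xi(x_{r'}ky_rv)\;y_{r'}K_{|r'|-\zeta}\,x_rK_{-\eta}.\tag{2.3}$$
By (K3), a term of this sum vanishes unless
$$\zeta-\theta\eta=|r'|+(-\theta|r|)+\beta\quad\text{for some }\beta\in Q^+\cap(1-\theta)Q.\tag{2.4}$$
All three summands on the right have level $\ge0$.

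Grade $U$ by $\Gamma=Q/(1-\theta)P\oplus P/2P$, with
$$\deg E_i=(\alpha_i,0),\qquad\deg F_i=(-\alpha_i,\alpha_i),\qquad\deg K_\nu=(0,\nu).$$
Then $B$ is a graded subalgebra. By (2.3) and (2.4), $\phi$ sends elements of weight $\mu$ to elements of degree $(\mu,\mu)$.

An ideal of $B$ is graded if and only if it is $\Sigma$-invariant. Indeed, conjugation by the $K_\nu$ with $\nu\in P^\theta$ separates degrees modulo torsion. The torsion of $\Gamma$ has exponent 2, so it is separated by $\Sigma=\operatorname{Hom}(\Gamma,\pm1)$.

### 2.2 Top vectors

The *top* of a simple finite-dimensional module is its subspace of maximal level. Let $H\subset A$ be the sum of the tops of all simple submodules. Equivalently, $H$ consists of the elements killed by all elements of $U^+$ of positive level. So $H$ is a subalgebra, stable under $U_\bullet$. We write $H_\mu$ for its weight spaces.

**Lemma 2.1.** *For each $\kappa\in P^+$ there is $e_\kappa\in H_{\kappa-\theta\kappa}\cap(K_{2\kappa}\triangleleft U)$ with $\phi(e_\kappa)=K_{\kappa+\theta\kappa}$.*

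*Proof.* In the module of lowest weight $-\kappa$, let $\xi$ be dual to the lowest weight vector, and let $v\neq0$ have weight $-\theta\kappa$. Then $v$ lies in the top and is killed by the $F_j$ with $j\in I_\bullet$. The element $a(\xi,v)$ has maximal level in its summand, so it lies in $H$.

The left side of (2.4) is zero. Hence $|r|$ has level zero, and $y_rv\ne0$ forces $|r|=0$. Then $|r'|=\beta=0$. The one remaining term of (2.3) is $\xi(kv)K_{\kappa+\theta\kappa}$, and $\xi(kv)\neq0$ by (K3). Put $e_\kappa=a(\xi,v)/\xi(kv)$. ∎

**Lemma 2.2.** *If $I\subset B$ is an ideal, $a\in H_\mu$ and $\phi(a)\in I$, then $a\in I^\dagger$.*

*Proof.* Write $a\triangleleft U=\bigoplus_{n\ge0}Y_n$, where $Y_n$ has level $\operatorname{lev}\mu-n$. Then $Y_0=a\triangleleft U_\bullet$, so $\phi(Y_0)\subset I$.

Suppose $\phi(Y_m)\subset I$ for all $m\le n$. Since $\Delta B_i-1\otimes F_i\in B\otimes U^{\ge0}$, equation (2.2) gives $\phi(Y_n\triangleleft F_i)\subset I$ for $i\in I_\circ$. The spaces $Y_n\triangleleft F_i$ generate $Y_{n+1}$ under $U_\bullet$, so $\phi(Y_{n+1})\subset I$. ∎

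**Lemma 2.3.** *The map $\phi$ is injective on each $H_\mu$.*

*Proof.* By Lemma 2.2 it suffices to show that $0^\dagger=0$. Since $\Delta\phi=(\phi\otimes\mathrm{id})\Delta$, the kernel of $\phi$ is a right coideal. By (2.1),
$$(a_1\triangleleft u)\otimes a_2=(1\otimes u_1)\,\Delta(a\triangleleft u_2)\,(1\otimes Su_3),$$
so $0^\dagger$ is also a right coideal. The coalgebra $U$ is pointed, so every nonzero right coideal contains a grouplike element. Thus, if $0^\dagger\ne0$, it contains some $K_{2\kappa}$ and hence $e_\kappa$. This contradicts Lemma 2.1. ∎

**Lemma 2.4.** *We have $B=\sum_{\nu\in P^\theta}\phi(H)K_\nu$.*

*Proof.* The right side is a subalgebra. For $j\in I_\bullet$ it contains $\phi(e_\rho)\triangleleft E_j$ and $\phi(e_\rho)\triangleleft F_j$. Since $(\rho+\theta\rho,\alpha_j)\neq0$, it therefore contains $E_j$ and $F_j$.

Let $\kappa=\sum_{i\in I_\circ}\omega_i$. Then $\theta\kappa=-\kappa$. So $e=e_\kappa$ spans the highest weight space of its summand, and $\phi(e)=1$. For $i\in I_\circ$, (2.2) gives
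$$\phi(e\triangleleft F_i)=(1-q^{2(\kappa,\alpha_i)})B_i .$$
With $\xi,v$ as in Lemma 2.1, put $g=a(\xi,F_iv)$. For $g$, the left side of (2.4) has level $-1$, so $\phi(g)=0$. Also $g\triangleleft E_i$ is a nonzero multiple of $e$. Hence, for a suitable scalar $c$, the element $e\triangleleft F_i-cg$ is a highest weight vector. Its image is a nonzero multiple of $B_i$. ∎

**Proposition 2.5.** *Let $J\subset A$ be a stable ideal.*

1. *The ideal $J_\dagger$ is graded, with degrees of the form $(\mu,\mu+\nu)$, where $\mu\in Q$ and $\nu\in P^\theta$. Its component of this degree is the directed union*
$$\bigcup_{\kappa\in P^+}\phi(J\cap H_{\mu+\kappa-\theta\kappa})\,K_{\nu-\kappa-\theta\kappa}.$$
2. *If $J_\dagger=B$, then $e_\kappa\in J$ for some $\kappa$.*
3. *For every $\Sigma$-invariant ideal $I\subset B$, we have $(I^\dagger)_\dagger=I$.*

*Proof.* By Lemma 2.2, $\phi(J\cap H)$ generates the ideal $J_\dagger$. By Lemma 2.4, $J_\dagger$ is then the sum of the spaces $\phi(J\cap H_{\mu'})K_{\nu'}$.

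If such a space has degree $(\mu,\mu+\nu)$, then for some $\kappa\in P$,
$$\mu'=\mu+\kappa-\theta\kappa,\qquad\nu'\equiv\nu-\kappa-\theta\kappa\pmod{2P^\theta}.$$
Changing $\kappa$ by an element of $P^\theta$ turns the congruence into an equality. Right multiplication by $e_{\kappa'}$ shows that the space indexed by $\kappa$ lies in the one indexed by $\kappa+\kappa'$. This proves (1).

If $1\in J_\dagger$, then (1) gives $a\in J\cap H_{\kappa-\theta\kappa}$ with $\phi(a)=\phi(e_\kappa)$. By Lemma 2.3, $a=e_\kappa$. This proves (2).

By (1) with $J=A$, every homogeneous element of $I$ has the form $\phi(a)K_\nu$ with $a\in H_\mu$. Lemma 2.2 gives $a\in I^\dagger$, which proves (3). ∎

## 3. A nonvanishing criterion

For a stable ideal $J$, let $m_J(\mu)$ be the multiplicity of the simple module of highest weight $\mu$ in $A/J$.

**Proposition 3.1.** *Let $J=\operatorname{Ann}_AL$ for a simple $U$-module $L$. Suppose that for every $n$ there is $\mu$ with $m_J(\mu)\ne0$ and $\langle\mu,\alpha_i^\vee\rangle\ge n$ for all $i\in I_\circ$. Then $J_\dagger\ne B$.*

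*Proof.* Let $\mathrm{pr}:U^{\ge0}\to U_\bullet^+U^0$ be the Hopf projection that kills the $E_i$ with $i\in I_\circ$. Put
$$\mathcal N=\{x\in U^+:(\mathrm{id}\otimes\mathrm{pr})\Delta x=x\otimes1\}.$$
This is a graded subalgebra with $\Delta\mathcal N\subset U^{\ge0}\otimes\mathcal N$. By Radford's decomposition, $U^+=\mathcal N\otimes U_\bullet^+$.

We first locate $e_\kappa$. With $\xi,v$ as in Lemma 2.1, it is a multiple of $K_\kappa\ell(\xi,v)$, where
$$\ell(\xi,v)=(\mathrm{id}\otimes\xi)\mathcal R(1\otimes v)=D_\kappa K_{\theta\kappa},\qquad 0\ne D_\kappa\in U^+ .$$
For dual bases $v_m,v_m^*$ we have $\Delta\ell(\xi,v)=\sum_m\ell(\xi,v_m)\otimes\ell(v_m^*,v)$. Since the black $F_j$ kill $v$, we have $\mathrm{pr}\,\ell(v_m^*,v)=v_m^*(v)K_{\theta\kappa}$. So $D_\kappa\in\mathcal N$. By Proposition 2.5(2), it suffices to show that no nonzero homogeneous element of $\mathcal N$ annihilates $L$.

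The ring $R=U/\operatorname{Ann}_UL$ is prime Noetherian. For a left $R$-module $M$, let $\operatorname{rk}M$ be the length of $\operatorname{Frac}(R)\otimes_RM$. This rank is additive, and it is positive on nonzero left ideals.

Let $\mathcal N_n$ be the part of $\mathcal N$ of height at most $n$, and let $\bar{\mathcal N}_n$ be its image in $R$. We claim that
$$\dim\mathcal N_n\le\operatorname{rk}R\cdot\dim\bar{\mathcal N}_n.\tag{3.1}$$

Choose $\mu$ as in the hypothesis, and a simple submodule $Y\subset A/J\subset R$ with highest weight vector $a$ of weight $\mu$. For $u\in\mathcal N_n$ define $T_u:Y\to R$ by
$$T_u(y)=y\triangleleft u=S(u_1)\,y\,u_2 .$$
Here $u_2\in\mathcal N_n$. So all the $T_u$ lie in the left $R$-module generated by the right multiplications by elements of $\bar{\mathcal N}_n$. The rank of that module is at most the right side of (3.1).

Let $f\in Y^*$ be the coefficient of $a$. Its annihilator in $U^+$ is $\sum_iU^+E_i^{\langle\mu,\alpha_i^\vee\rangle+1}$. Only black nodes contribute in height at most $n$, so this annihilator meets $\mathcal N_n$ in zero.

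Take a homogeneous basis $u_1,\dots,u_m$ of $\mathcal N_n$, ordered by increasing height. There are weight vectors $y_l\in Y$ with $f(y_l\triangleleft u_{l'})=\delta_{ll'}$. For weight reasons, $T_{u_{l'}}(y_l)=\delta_{ll'}a$ whenever $l'\ge l$. So evaluation at $y_l$ maps $\sum_{l'\ge l}RT_{u_{l'}}$ onto $Ra\neq0$ and kills $\sum_{l'>l}RT_{u_{l'}}$. Therefore $\sum_lRT_{u_l}$ has rank at least $m$, which proves (3.1).

Now suppose that a nonzero element $D\in\mathcal N$ of height $n_0$ annihilates $L$. Since $\mathcal N$ is a domain, $\dim\bar{\mathcal N}_n\le\dim\mathcal N_n-\dim\mathcal N_{n-n_0}$. By (3.1),
$$\dim\mathcal N_{n-n_0}\le\Big(1-\frac1{\operatorname{rk}R}\Big)\dim\mathcal N_n\quad\text{for all }n .$$
This contradicts the polynomial growth of $\mathcal N$. ∎

## 4. Asymptotic multiplicities

Let $\mathfrak a=P\otimes\mathbb R$, $N=|\Phi^+|$ and $\pi=\prod_{\alpha>0}\alpha$. For a nonzero $F=\sum c_\nu e^\nu\in\mathbb Q[P]^W$, put
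$$m_F(\mu)=\sum_\nu c_\nu\dim V(\mu)_\nu .$$
The function $m_F$ determines $F$. Let $F^\circ$ be the lowest nonzero homogeneous term in the Taylor series of $F(x)=\sum c_\nu e^{i(\nu,x)}$, and put $d(F)=2N-\deg F^\circ$.

**Lemma 4.1.** *Suppose $m_F\ge0$. For every $W$-invariant Schwartz function $g$ on $\mathfrak a$,*
$$\lim_{n\to\infty}n^{-d(F)}\sum_\mu m_F(\mu)\dim V(\mu)\,g\Big(\frac{\mu+\rho}n\Big)=c\int_{\mathfrak a}F^\circ\,\frac{\widehat{\pi g}}{\pi}\,dx,\tag{4.1}$$
*where $c\ne0$ depends only on $\Phi$. The limit is a nonzero positive measure on the closed dominant chamber, and it determines $F^\circ$. Moreover,*
$$\sum_{|\mu|\le n}m_F(\mu)\dim V(\mu)\asymp n^{d(F)} .$$

*Proof.* The number $m_F(\mu)$ is the average of $F\cdot\overline{\operatorname{ch}V(\mu)}$ over $\mathfrak a/2\pi Q^\vee$. Suppose first that $\hat g$ has compact support, and let $\delta$ be the Weyl denominator. By Weyl's character and dimension formulas and Poisson summation, for large $n$ the sum in (4.1) is a constant multiple of
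$$n^{N+\dim\mathfrak a}\int_{\mathfrak a}F(x)\,\overline{\delta(x)}^{\,-1}\,\widehat{\pi g}(nx)\,dx .$$
Substituting $x=y/n$ gives (4.1) for such $g$.

Choose such a $g$ with $g\ge0$, and with $g\ge1$ on the unit ball. This gives the upper growth bound. So the rescaled measures are uniformly tempered, and (4.1) extends to all invariant Schwartz functions by density.

The map $g\mapsto\widehat{\pi g}/\pi$ is a bijection of the space of invariant Schwartz functions. So the limit is nonzero and determines $F^\circ$. The lower growth bound follows. ∎

Call an irreducible $W$-submodule $\sigma$ of $\mathbb C[\mathfrak h]$ *univalent* if it lies in a single degree, and its isomorphism class occurs once in that degree and in no lower degree. If $\sigma$ is univalent for a reflection subgroup, then $\mathbb CW\sigma$ is univalent for $W$ [Ca, §11.2]. In particular, $\sigma_{\mathfrak k}$ is univalent.

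For univalent $\sigma$ and a real polynomial $0\ne p\in\sigma$, put $\mathsf Q_\sigma=\sum_{w\in W}(wp)^2$. Up to a positive scalar, this does not depend on $p$.

**Lemma 4.2.** *If $\sigma$ is univalent and $\mathsf Q_\sigma$ is proportional to $\mathsf Q_{\sigma_{\mathfrak k}}$, then $\sigma=\sigma_{\mathfrak k}$.*

*Proof.* *Types A, B, C.* The representation $\sigma$ is generated by a product over the blocks of a set partition [Ca, §11.4]. In type A each factor is a Vandermonde determinant. In types B and C each factor is a Vandermonde determinant in the squares of the variables, possibly multiplied by the product of those variables. All monomials of such a product have the same multiset of exponents, and this multiset determines $\sigma$. It can be read from the lexicographically leading monomial of $\mathsf Q_\sigma$.

*Type $D_n$.* The previous case shows that $\sigma$ and $\sigma_{\mathfrak k}$ generate the same $W(B_n)$-module. This suffices unless $\mathfrak k=\mathfrak{gl}_n$ with $n$ even. In that case we must distinguish $\sigma_{\mathfrak k}$ from its image under one sign change. Exactly one of the two polynomials $\mathsf Q$ vanishes at a generic point $(x_1,x_1,x_2,x_2,\dots)$.

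*Exceptional types.* The possible degrees of $\sigma_{\mathfrak k}$ are:

| $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| 2 | 10, 16 | 16, 20 | 28, 31, 36 | 56, 64 |

By [Ca, §13.2], each is the lowest degree of exactly one irreducible representation, except for degree 16 in $F_4$. There the two candidates are the Macdonald representations of $B_4$ and $C_4$. Only the first vanishes on every long root hyperplane. ∎

## 5. Primitive ideals of the quantum group

Fix $s\in T$ with $\lambda=\lambda_s$ dominant. Choose $\Lambda\in T$ with $\Lambda^2q^{2\rho}=s$. For $\xi\in\lambda+P$ we use the following notation.

- $M_\xi$ and $L_\xi$ are the Verma and simple $U$-modules of highest weight $\Lambda q^{\xi-\lambda}$.
- $\bar M_\xi$ and $\bar L_\xi$ are the Verma and simple $\mathfrak g_s$-modules of highest weight $\xi-\rho_s$, where $\rho_s$ is the Weyl vector of $\Phi_s$.

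Put $M=M_\lambda$. Let $\mathfrak m_s$ be its annihilator in the centre $Z(U)\cong\mathbb F[T]^W$. Let $\mathcal L(M,Y)$ be the sum of the finite-dimensional submodules of $\operatorname{Hom}_{\mathbb F}(M,Y)$.

We use standard facts about category $\mathcal O$ with weights in $\Lambda q^P$ [Jo, VY]: finite length, BGG reciprocity, and the strong linkage principle. The last says that $[M_\xi:L_\eta]\ne0$ exactly when $\eta$ is reached from $\xi$ by a decreasing chain of reflections in $W_s$. In particular, $M$ is projective.

We also use the Joseph–Letzter annihilator theorem [JL], [VY, Theorem 4.41]:
$$A/A\mathfrak m_s\ \cong\ \mathcal L(M,M).\tag{5.1}$$
The references use the left adjoint action. The isomorphism $U_q^{\rm cop}\cong U_{q^{-1}}$ converts their statement into ours.

### 5.1 Multiplicities in Verma modules

We claim no novelty for the next result; compare [FL]. We include the argument of Soergel and Fiebig because we need it for every $s$.

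**Proposition 5.1.** *We have $[M_\xi:L_\eta]=[\bar M_\xi:\bar L_\eta]$ for all $\xi,\eta\in\lambda+P$.*

*Proof.* Let $\mathbb S$ be the completed symmetric algebra of $P\otimes\mathbb F$. Deform $\mathcal O$ over $\mathbb S$ by multiplying the eigenvalues of $K_\nu$ by $e^\nu$. We use the usual formal properties of this deformation, whose proofs rest only on the triangular decomposition [So, Fi]:

- projectives and block decompositions lift from the residue field;
- projectives have Verma flags;
- Hom from a projective to a module with a Verma flag is free and commutes with base change.

Until the last paragraph of the proof, $M_\xi$ and its projective cover $\mathcal P_\xi$ denote the deformed modules.

Fix a regular dominant $\zeta\in\lambda+P$, and let $w_s$ be the longest element of $W_s$. Put $\mathbb V=\operatorname{Hom}(\mathcal P_{w_s\zeta},-)$. The antidominant simple module is a Verma module. By linkage and growth, it occurs exactly once in each Verma module of its orbit. So $\mathbb VM_{x\zeta}\cong\mathbb S$ for $x\in W_s$.

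Stabilizers in $W$ of points of $T$ are generated by reflections, so $sq^{2(\zeta-\lambda)}$ has trivial stabilizer. The completion of $Z(U)$ at this point is therefore a second copy of $\mathbb S$, acting on $M_{x\zeta}$ through $x$. Thus $\mathbb V$ takes values in $\mathbb S$-bimodules.

*Step 1: $\mathbb V$ is fully faithful on projectives.* Both Hom spaces are reflexive, so we may localize and complete at a height-one prime $\mathfrak p$. Unless $\mathfrak p=(\beta)$ with $\beta\in\Phi_s$, all linkage classes become singletons and the claim is clear.

For $\mathfrak p=(\beta)$ the classes are pairs $\{x\zeta,s_\beta x\zeta\}$. The indecomposable projectives of a class are the upper Verma module $M^+$ and an extension $\mathcal P$ of the lower Verma module by $M^+$. We claim that
$$\operatorname{End}\mathcal P=\{(a,b)\in\mathbb S_{\mathfrak p}^2:a\equiv b\bmod\beta\}.\tag{5.2}$$
The inclusion $\subset$ holds because $\operatorname{End}\mathcal P$ is local. The inclusion $\supset$ holds because the two copies of $\mathbb S$ generate the right side. On this class $\mathbb V=\operatorname{Hom}(\mathcal P,-)$, and (5.2) shows that it is fully faithful on $\mathcal P$ and $M^+$.

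*Step 2: wall crossing.* Let $r=s_\alpha$ be a simple reflection of $W_s$. Since $\langle P,\alpha^\vee\rangle=\mathbb Z$, there is a dominant $\mu\in\lambda+P$ with stabilizer $\{1,r\}$. Tensoring with the modules of extremal weights $\pm(\mu-\zeta)$ and projecting to blocks gives biadjoint functors $\mathcal T_{\rm on}$ and $\mathcal T_{\rm out}$.

Comparing lengths of weights shows that $\mathcal T_{\rm on}M_{x\zeta}=M_{x\mu}$, and that $\mathcal T_{\rm out}M_{x\mu}$ has Verma factors $M_{x\zeta}$ and $M_{xr\zeta}$. Hence $\mathcal T_{\rm out}\mathcal P_{w_s\mu}=\mathcal P_{w_s\zeta}$, and so $\mathbb V=\operatorname{Hom}(\mathcal P_{w_s\mu},\mathcal T_{\rm on}-)$.

Put $\mathcal T_r=\mathcal T_{\rm out}\mathcal T_{\rm on}$, and let $Y$ have a Verma flag. The unit $1\to\mathcal T_{\rm on}\mathcal T_{\rm out}$ gives a map $\mathbb VY\to\mathbb V\mathcal T_rY$. This map is right $\mathbb S^r$-linear, as one sees over $\operatorname{Frac}\mathbb S$, where $Y$ is a sum of Verma modules. So it induces a natural map
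$$\mathbb VY\otimes_{\mathbb S^r}\mathbb S\to\mathbb V\mathcal T_rY .$$
For $Y=M_{x\zeta}$ we have $\mathcal T_{\rm on}\mathcal T_{\rm out}M_{x\mu}\cong M_{x\mu}^{\oplus2}$. Adjunction therefore identifies the target with $\operatorname{End}(\mathcal T_{\rm out}M_{x\mu})\subset\mathbb S^2$. The source maps isomorphically onto the pairs that are congruent modulo $x\alpha$.

At the prime $(x\alpha)$, the module $M_{x\mu}$ is projective, and hence so is $\mathcal T_{\rm out}M_{x\mu}$. By (5.2), every endomorphism is such a pair. So the natural map is an isomorphism for Verma modules, and by exactness for all $Y$.

*Step 3: conclusion.* Let $x=r_1\cdots r_l$ be a reduced expression. By Steps 1 and 2, $\mathbb V\mathcal P_{x\zeta}$ is the unique indecomposable summand of $\mathbb S\otimes_{\mathbb S^{r_1}}\cdots\otimes_{\mathbb S^{r_l}}\mathbb S$ whose support contains the graph of $x$. By BGG reciprocity, its generic rank on the graph of $y$ is $[M_{y\zeta}:L_{x\zeta}]$. The same description holds for $\mathfrak g_s$. This proves the regular case.

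Finally, translation from $\zeta$ to any dominant $\mu$ preserves Verma modules and dual Verma modules. So it sends $L_{x\zeta}$ to $L_{x\mu}$ or to zero. This determines the singular characters from the regular ones, in the same way on both sides. ∎

### 5.2 Prime stable ideals

For $\xi\in\lambda+P$, let $\sigma_\xi$ be the Goldie rank representation of $\bar J_\xi=\operatorname{Ann}\bar L_\xi$, and let $a_\xi$ be its degree. Write $[\bar L_\xi]=\sum c_\eta[\bar M_\eta]$. We need three classical results [Ja, Kap. 10 and 14], [BV], [Vo1].

- **(C1)** The representation $\sigma_\xi$ is univalent for $W_s$. If $\bar J_\xi\subsetneq\bar J_\eta$, then $a_\xi<a_\eta$.
- **(C2)** Every constituent other than $\sigma_\xi$ of the $W_s$-module generated by $\sum c_\eta e^\eta$ occurs in $\mathbb C[\mathfrak h]$ only in degrees $>a_\xi$.
- **(C3)** If the bimodule $\mathcal L(\bar M_\lambda,\bar L_\xi)$ is nonzero, its Gelfand–Kirillov dimension is $|\Phi_s|-2a_\xi$. This is also the growth exponent of the total dimension of its isotypic components with $|\mu|\le n$.

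Call a proper stable ideal *prime* if it is prime with respect to products of stable ideals.

**Proposition 5.2.**

1. *The prime stable ideals of $A$ containing $\mathfrak m_s$ are the ideals $J_\xi=\operatorname{Ann}_AL_\xi$ with $\xi\in W_s\lambda$.*
2. *We have $J_\xi\subset J_\eta$ if and only if $\bar J_\xi\subset\bar J_\eta$.*
3. *For $J=J_\xi$, we have $m_J=m_{F_J}$ for some $F_J\in\mathbb Q[P]^W$, and $F_J^\circ$ is proportional to $\mathsf Q_{\mathbb CW\sigma_\xi}$.*

*Proof.* **Part (1).** The multiplicity of $V(\mu)$ in $\mathcal L(M,Y)$ is $\dim\operatorname{Hom}_U(M\otimes V(\mu),Y)$. So $\mathcal L(M,-)$ is exact on $\mathcal O$.

For a finite-dimensional stable subspace $V\subset A$, apply this functor to the surjection $M\otimes V\to VM$. This gives $\mathcal L(M,VM)=V\mathcal L(M,M)$. Together with (5.1), it shows that every stable ideal $J\supset\mathfrak m_s$ satisfies
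$$A/J\cong\mathcal L(M,M/JM),\qquad J=\operatorname{Ann}_A(M/JM).\tag{5.3}$$
If $J$ is prime, it is therefore the annihilator of a composition factor of $M/JM$. Conversely, each $J_\xi$ is prime, because $J'L_\xi$ is a $U$-submodule for every stable ideal $J'$.

**Leading terms.** For $\xi\in\lambda+P$, put $f_\xi=\sum c_\eta e^{\eta-\lambda}$. Let $\bar F_\xi$ and $F_\xi$ be its averages over $W_s$ and over $W$.

Since $M$ is projective, $\dim\operatorname{Hom}(M\otimes V,M_\eta)=\dim V_{\eta-\lambda}$. By Proposition 5.1, the multiplicity function of $\mathcal L(M,L_\xi)$ is thus $m_{F_\xi}$. In the same way, $\bar F_\xi$ gives the multiplicities of $\mathcal L(\bar M_\lambda,\bar L_\xi)$.

Suppose $\bar F_\xi\ne0$. By (C3) and Lemma 4.1 for $[\mathfrak g_s,\mathfrak g_s]$, it vanishes to order exactly $2a_\xi$. Decompose the two factors $\sum c_\eta e^\eta$ and $e^{-\lambda}$ into $W_s$-isotypic parts. Only products of parts of the same type survive averaging. By (C2), only the type $\sigma_\xi$ contributes in degree $2a_\xi$.

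So $\bar F_\xi^\circ$ is a nonzero multiple of $\sum_{w\in W_s}(wp)^2$, for a real $p\in\sigma_\xi$. Averaging over $W$ gives
$$F_\xi\ne0\iff\bar F_\xi\ne0,\qquad\text{and in that case }F_\xi^\circ\propto\mathsf Q_{\mathbb CW\sigma_\xi}.\tag{5.4}$$

**Part (2).** We follow the ideas of [BG, Vo2]. By (5.1), every homomorphism $M\otimes V\to M\otimes V'$ is given by a matrix over $A$, unique modulo $A\mathfrak m_s$. This matrix can be chosen to intertwine $Y\otimes V\to Y\otimes V'$ for all $U$-modules $Y$.

So an idempotent $p\in\operatorname{End}(M\otimes V)$ defines an exact functor $\mathcal T_p$ on modules killed by $\mathfrak m_s$. We have $\mathcal T_pY=0$ exactly when the entries of $p$ kill $Y$. We claim that
$$J_\xi\subset J_\eta\iff\big(\mathcal T_pL_\xi=0\text{ implies }\mathcal T_pL_\eta=0,\text{ for all }p\big).\tag{5.5}$$

The forward implication is clear. Suppose $J_\xi\not\subset J_\eta$. For large $n$, the ideal $I=J_\xi^n+A\mathfrak m_s$ satisfies $I^2M=IM$, and also $IL_\eta=L_\eta$. Choose a finite-dimensional stable $V\subset I$ with $VM=IM$. Let $p$ project $M\otimes V$ onto a projective cover of $IM$, along a complement inside the kernel of $M\otimes V\to IM$.

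For every $Y$, the action map $\mathcal T_pY\to Y$ has image $IY$. Thus $\mathcal T_pL_\eta\ne0$. Also $\mathcal T_p(IM)$ maps onto $IM$, so it equals the projective cover $\mathcal T_pM$. Hence $\mathcal T_p(M/IM)=0$. By (5.3) the entries of $p$ lie in $I$, so $\mathcal T_pL_\xi=0$. This proves (5.5).

Next we claim that, for $x\in W_s$,
$$[\mathcal T_pM]=\sum n_\zeta[M_\zeta]\quad\Longrightarrow\quad[\mathcal T_pM_{x\lambda}]=\sum n_\zeta[M_{x\zeta}].\tag{5.6}$$
For any $\Lambda'\in T$, the chosen matrix for $p$ acts on $M(\Lambda')\otimes V$. This module has a canonical filtration with subquotients $M(\Lambda'q^\nu)\otimes V_\nu$. Let $\operatorname{tr}_\nu$ be the trace of the induced operator on $V_\nu$.

The function $\operatorname{tr}_\nu$ is regular in $\Lambda'$. It depends only on $s'=\Lambda'^2q^{2\rho}$, because the characters $K_\nu\mapsto\pm1$ of $U$ restrict to the counit on $A$. For very dominant $\kappa$, decompose the inclusion $M(q^{w\cdot\kappa})\otimes V\subset M(q^\kappa)\otimes V$ by central characters. This gives
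$$\operatorname{tr}_{w\nu}(ws')=\operatorname{tr}_\nu(s')$$
at $s'=q^{2(\kappa+\rho)}$, and hence everywhere by Zariski density. On $W_ss$ these traces are ranks of idempotents, which proves (5.6).

For primitive $p$, the modules $\mathcal T_pM$ are exactly the projective covers of the $L_\zeta$ with $\zeta\in\lambda+P$ and $F_\zeta\ne0$. By BGG reciprocity and (5.6), the Verma multiplicities determine whether $\mathcal T_pL_\xi=0$.

Statements (5.5) and (5.6) hold for $\mathfrak g_s$ with the same proofs. There too it suffices to test $\zeta\in\lambda+P$, because translation to a regular weight of $\lambda+P$ kills no module. By Proposition 5.1 and (5.4), the quantum and classical criteria coincide. This proves (2).

**Part (3).** By (5.3), we may take $F_J=\sum_\eta[M/JM:L_\eta]F_\eta$. Every $\eta$ that occurs has $J_\eta\supset J$. By (2) and (C1), either $\sigma_\eta=\sigma_\xi$ or $a_\eta>a_\xi$.

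A product of those $J_\eta$ with $F_\eta\ne0$ kills $A/J$, so one of them equals $J$. Leading terms of equal degree cannot cancel, since by Lemma 4.1 they correspond to positive measures. Now (3) follows from (5.4). ∎

## 6. Proof of Theorem A

Let $C$ be the cone of dominant $x\in\mathfrak a$ with $\theta x=-x$. It is generated by $(1-\theta)P^+$, and also by the weights $\omega_i+\omega_{\tau i}$ with $i\in I_\circ$. Put
$$\pi_\circ=\prod_{\alpha\in\Phi^+\setminus\Phi_\bullet}\alpha,\qquad D=\dim C+\deg\pi_\circ .$$
Let $\varpi$ be the measure $\pi_\circ(x)\,dx/\pi_\circ(\rho)$ on $C$, with $dx$ normalized by the lattice $(1-\theta)P$. Weyl's formula gives
$$\dim V(\mu)=\dim V(\mu)^{\rm top}\;\pi_\circ(\mu+\rho)/\pi_\circ(\rho).\tag{6.1}$$

Let $F_{\mathfrak k}$ be the $W$-average of $|W_{\mathfrak k}|^{-1}\prod_{\alpha\in\Phi_{\mathfrak k}}(1-e^\alpha)$. Then $F_{\mathfrak k}^\circ\propto\mathsf Q_{\sigma_{\mathfrak k}}$. By Weyl's integration formula, $m_{F_{\mathfrak k}}(\mu)$ is the dimension of the $\mathfrak k$-invariants in the simple $\mathfrak g$-module of highest weight $\mu$.

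By the Cartan–Helgason theorem, this dimension is 1 for $\mu\in P^+\cap(1-\theta)P$ and 0 otherwise. So $d(F_{\mathfrak k})=D$, and the limit measure of $F_{\mathfrak k}$ is $\varpi$.

### From modules to ideals

Let $X\in\operatorname{Irr}B$. Put $I=\bigcap_{\sigma\in\Sigma}\operatorname{Ann}X^\sigma$ and $J=J(X)=I^\dagger$.

The ideals $I$ and $\operatorname{Ann}X$ have the same homogeneous elements, so Lemma 2.2 gives $J=(\operatorname{Ann}X)^\dagger$. Since $J'\mapsto J'_\dagger$ preserves products, $J$ is prime. By Schur's lemma it contains some $\mathfrak m_s$. So $J=J_\xi$ for some $\xi$, by Proposition 5.2(1).

By Proposition 2.5(3), $J_\dagger=I$. Therefore $J$ determines the orbit $\Sigma X$, and
$$B/B\phi(J)\cong\prod_{X'\in\Sigma X}\operatorname{End}X' .$$

We now compute $F_J^\circ$. Put $\bar H=H/(H\cap J)$, and let $b_\nu$ be the dimension of $B/I$ in degree $(\nu,\nu)$. Multiplication by the $K_{\nu'}$ with $\nu'\in P^\theta$ shows that $b_\nu$ depends only on $\nu$ modulo $(1-\theta)P$, and that
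$$\sum_{\nu\in Q/(1-\theta)P}b_\nu=2^{-\operatorname{rk}P^\theta}\dim B/I .$$
By Lemma 2.2, $\dim\bar H_\nu\le b_\nu$. By Proposition 2.5(1), in each coset equality holds on a translate of the monoid $(1-\theta)P^+$. This monoid contains a translate of $C\cap(1-\theta)P$.

Only finitely many cosets occur. So the tops in $A/J$ have bounded size, and their weights lie within bounded distance of $C$. By (6.1), the sums in (4.1), scaled by $n^{-D}$, are Riemann sums for the measure $2^{-\operatorname{rk}P^\theta}\dim(B/I)\,\varpi$. Lemma 4.1 now gives
$$F_J^\circ=2^{-\operatorname{rk}P^\theta}\,|\Sigma X|\,(\dim X)^2\,F_{\mathfrak k}^\circ.\tag{6.2}$$
By Proposition 5.2(3) and Lemma 4.2, $\sigma_\xi\subset\sigma_{\mathfrak k}$. With Proposition 5.2(2), we obtain a well-defined injection $\Sigma X\mapsto(s,\bar J_\xi)$ into the set in Theorem A.

### From ideals to modules

Let $J=J_\xi$ with $\sigma_\xi\subset\sigma_{\mathfrak k}$. Then $F_J^\circ\propto F_{\mathfrak k}^\circ$, so the limit measure of $m_J$ is a positive multiple of $\varpi$. Relative interior points of $C$ pair positively with every white simple root. So Proposition 3.1 applies, and $J_\dagger\ne B$.

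We show that $B/J_\dagger$ is finite-dimensional. Fix a set of representatives $\nu$ of $Q/(1-\theta)P$. It suffices to bound the number $m$ of linearly independent homogeneous elements $z_1,\dots,z_m\in B/J_\dagger$ whose degrees $(\nu_l,\nu_l)$ come from this set.

By Proposition 2.5(1), there are $\kappa_0\in P^+$ and $a_l\in H_{\nu_l+\kappa_0-\theta\kappa_0}$ with
$$\phi(a_l)\equiv z_lK_{\kappa_0+\theta\kappa_0}\pmod{J_\dagger}.$$
Let $\kappa=\sum n_i\omega_i$, where $i$ runs over representatives of $I_\circ/\tau$ and $n\le n_i<2n$. The $m\,n^{\dim C}$ elements $a_le_\kappa$ are linearly independent modulo $J$. Indeed, two of them have the same weight only if they have the same $\kappa$ and the same $\nu_l$, and within one weight we may apply $\phi$.

These $e_\kappa$ are highest weight vectors whose weights are orthogonal to the black roots, so they are $U_\bullet$-invariant. Hence $a_le_\kappa$ lies in tops of modules $V(\mu)$ with $\mu-(\kappa-\theta\kappa)$ in a finite set independent of $n$. By (6.1) and Lemma 4.1, for large $n$,
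$$c_1\,m\,n^D\le\sum_{|\mu|\le c_2n}m_J(\mu)\dim V(\mu)\le c_3n^D,$$
with positive constants $c_1,c_2,c_3$ independent of the $z_l$. So $m\le c_3/c_1$.

Now choose a simple module $X$ of the nonzero finite-dimensional algebra $B/J_\dagger$. Then $J\subset J(X)$. The Goldie rank representations of both ideals have degree $|\Phi_{\mathfrak k}^+|$. By (C1) and Proposition 5.2(2), $J=J(X)$. This proves the bijection.

### The dimension formula

Suppose $\Phi_s$ is conjugate to $\Phi_{\mathfrak k}$. Then $a_\xi=|\Phi_s^+|$, so $\bar L_\xi$ is finite-dimensional and $\xi=\lambda$. By Proposition 5.2(2), $M/JM=L_\lambda$. So $F_J$ is the $W$-average of
$$|W_s|^{-1}\,|\operatorname{ch}\bar L_\lambda|^2\prod_{\alpha\in\Phi_s}(1-e^\alpha).$$
Hence $F_J^\circ=(\dim\bar L_\lambda)^2F_{\mathfrak k}^\circ$, and (6.2) gives the formula. ∎

## 7. Proof of Theorem B

In this section $\mathfrak g$ is simply laced, $\mathfrak k$ is semisimple, and all modules are finite-dimensional.

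### 7.1 Preliminaries

The lattice $Q^\theta$ has as basis the black simple roots, except in type DI with $p=n-1$, where it has basis $\alpha_{n-1}-\alpha_n$. Each corresponding $K_\nu$ is the Cartan generator of a copy of $U_q(\mathfrak{sl}_2)$ in $B_0$. So it is diagonalizable on every module, with eigenvalues in $\pm q^{\mathbb Z}$.

Thus every module is a direct sum of sign twists of *type 1* modules, meaning those on which all these eigenvalues lie in $q^{\mathbb Z}$. The $E_j$, the $F_j$ and the nonsplit $B_i$ have nonzero weight, so they act nilpotently.

Let $\mathcal A=\mathbb C[q]_{(h)}$. Let $U_{\mathcal A}$ be generated by $E_i,F_i,K_\nu$ and $(K_\nu-1)/h$, for $\nu\in Q$. Put $B_{\mathcal A}=B_0\cap U_{\mathcal A}$. Then $B_{\mathcal A}/hB_{\mathcal A}\cong U(\mathfrak k)$ [Ko1, Theorem 10.8].

By the PBW theorem [LYZ, Ko1], the lowest-level component of an element of $B_0$ lies in $U^-U_\bullet^+\mathbb F[Q^\theta]$. For an element of $B_{\mathcal A}$, this component is an integral polynomial in the generators. Replace each white $F_i$ in that polynomial by $B_i$, subtract, and repeat. This proves:

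$(*)$ An element of $B_{\mathcal A}$ whose components all have level $\ge-m$ is an $\mathcal A$-combination of words in $B_i,E_j,F_j,K_\nu,(K_\nu-1)/h$, each containing at most $m$ letters $B_i$.

A *lattice* in a module $X$ means a $B_{\mathcal A}$-stable $\mathbb C[[h^{1/m}]]$-form of $X\otimes\Omega$, for some $m$.

### 7.2 Classical modules

**Lemma 7.1.** *Every classical module has a lattice.*

*Proof.* An extension of modules with lattices has a lattice, as one sees by rescaling the off-diagonal block. So assume $X$ is simple.

Let $1_\eta$ be the weight projections of $X$. Call the operators $B_i1_\eta$, $E_j1_\eta$ and $F_j1_\eta$ *letters*. Give the first kind a large degree $d$, and the others degree 1. Let $\mathrm v$ be the $h$-adic valuation.

Suppose every word in the letters has integral trace. The ring generated over $\mathbb C[[h^{1/m}]]$ by the letters and the $1_\eta$ spans $\operatorname{End}X$, by Burnside's theorem. The trace form is nondegenerate, so this ring is a finitely generated module and preserves a lattice. By $(*)$, so does $B_{\mathcal A}$.

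Suppose instead that some word has nonintegral trace. Traces of words are multihomogeneous rational polynomials in the traces of words of bounded length [Pr]. So
$$r=\min_w\ \mathrm v(\operatorname{tr}w)/\deg w<0$$
is attained. Multiply each letter $x$ by $h^{-r\deg x}$. Now all traces are integral, and some nonempty word has unit trace. As above, the rescaled letters and the $1_\eta$ preserve a $\mathbb C[[h^{1/m}]]$-form. Reduce it modulo the maximal ideal.

By $(*)$, a Serre polynomial in the $B_i$ and $F_j$ is a combination of words with fewer white letters. The same holds for $[E_j,B_i]$. For large $d$ these lower terms vanish in the reduction, as does $[E_j,F_{j'}]$.

So the reduced generators define a representation of the nilpotent Lie algebra $\mathfrak n^-\oplus\mathfrak n_\bullet^+$. Each generator acts nilpotently, because its eigenvalues were integral before rescaling. By Lie's theorem, the generators are simultaneously strictly triangular. Hence every nonempty word in the letters is nilpotent in the reduction. This contradicts the existence of a unit trace. ∎

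The $h$-adic completion of $B_{\mathcal A}$ is a flat deformation of $U(\mathfrak k)$. By Whitehead's lemmas it is isomorphic to $U(\mathfrak k)[[h]]$, and every formal deformation of a $\mathfrak k$-module is trivial.

So, over $\Omega$, the modules with a lattice form a semisimple category, and its simple objects correspond by reduction to the simple $\mathfrak k$-modules. These modules are classical.

They have no self-extensions, so their orbits in the representation varieties are open. These varieties are defined over $\mathbb F$, and the $\mathbb F$-points are dense. So the modules are defined over $\mathbb F$.

This proves part (2) and complete reducibility of classical modules. Types AII, DII and EIV have no split nodes, so there every type 1 module is classical. This proves the theorem in those types.

### 7.3 Nonclassical modules

In the remaining types, the split nodes form a connected diagram with at least two nodes. Two adjacent split generators generate $U_q'(\mathfrak{so}_3)$. By [IK], the modules of that algebra are completely reducible. On a simple one, the eigenvalues of both generators all have the same one of the following three forms.

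- *Integral:* $\dfrac{q^m-q^{-m}}{q-q^{-1}}$ with $m\in\mathbb Z$.
- *Spin:* the same expression with $m\in\frac12+\mathbb Z$.
- *Nonclassical:* $\pm\sqrt{-1}\,\dfrac{q^m+q^{-m}}{q-q^{-1}}$ with $m\in\frac12+\mathbb Z$.

So all split generators induce the same decomposition of a $B_0$-module into three parts. These parts are submodules. This is clear when all nodes are split, and in type DI the nonsplit generators commute with $B_1$.

We now exchange the last two kinds. Let $\mathcal C$ be the algebra generated by elements $\gamma_i$ with
$$\gamma_i^2=1,\qquad\gamma_i\gamma_j=(-1)^{(\alpha_i,\alpha_j)}\gamma_j\gamma_i .$$
Adjoin to $U_q(\mathfrak g)$ commuting involutions $\kappa_i$ that act by conjugation on weight $\nu$ as $(-1)^{(\alpha_i,\nu)}$. In type DI with $p<n$, also impose $\gamma_{n-1}=\gamma_n$ and $\kappa_{n-1}=\kappa_n$. The defining relations show that
$$F_i\mapsto F_i\otimes\gamma_i,\qquad E_i\mapsto-E_i\kappa_i\otimes\gamma_i,\qquad K_i\mapsto K_i\kappa_i\otimes1$$
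defines a homomorphism from $U_{-q}(\mathfrak g)$.

Let $B_0'$ be the ıquantum group at $-q$, with generators $B_i'$. For suitable signs of its nonsplit parameters, this homomorphism sends $B_i'$ to $B_i\otimes\gamma_i$.

This is immediate except at the node $p\le n-2$ in type DI. There $T_{w_\bullet}(E_p)$ is an iterated $q$-commutator, of weight congruent to $\alpha_p+\alpha_{n-1}+\alpha_n$ modulo $2Q$. The homomorphism carries $(-q)$-commutators to $q$-commutators. The accompanying factors multiply to $\pm\kappa_p\otimes\gamma_p$, with a sign independent of $q$, as required.

Let $X$ be a $B_0$-module. For black $j\ne n$, let $\kappa_j$ act by $(-1)^m$ on the $\pm q^m$-eigenspaces of $K_j$, and let $\kappa_n$ act as $\kappa_{n-1}$. Then $\Theta X=X\otimes\mathcal C$ is a $B_0'$-module.

The functor $\Theta$ is exact and commutes with sign twists. It changes the eigenvalues of split generators only by signs. Since $(-q)^{1/2}=\pm\sqrt{-1}\,q^{1/2}$, it exchanges the spin and nonclassical kinds.

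Apply the construction a second time. On $\Theta^2X$, the $K_\nu$ act as on $X$, and each other generator $x_i$ acts as $x_i\otimes\gamma_i\otimes\gamma_i$. The elements $\gamma_i\otimes\gamma_i$ are commuting involutions. So $\Theta^2$ is a direct sum of sign-twist functors, one of which is the identity.

A short exact sequence of nonclassical modules splits after applying $\Theta$, by §7.2 at $-q$. It is a direct summand of its image under $\Theta^2$, so it splits. This proves part (1).

Finally, let $X$ be simple, and let $Y$ and $Y'$ be simple summands of $\Theta X$. Then $\Theta Y$ contains a twist of $X$, so $\Theta^2Y$ contains a twist of $Y'$. Hence $Y'$ is a twist of $Y$. So $\Theta$ induces a bijection between the $\Sigma_0$-orbits of simple nonclassical modules at $q$ and those of simple spin modules at $-q$.

A sign twist that preserves type 1 acts on $B_0'$ as a twist with $\epsilon=1$. By part (2), the orbits of spin modules therefore correspond to the genuine simple $\mathfrak k$-modules modulo the twists $t$. This proves part (3). ∎
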